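\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ux}{\underline x}

\begin{document}

\title{Basins of attraction in Hopfield networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C32, 82D30, 68T07}
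\keywords{Hopfield model, basin of attraction, critical overlap, mixed memories, dynamical mean-field theory.}

\begin{abstract}
We consider the classical Hopfield model with $N$ neurons and $M$ random patterns, and ask which initial conditions lead to a pattern and which to a spurious memory.

When $M/N\to\alpha$ and $\alpha$ is small, we prove that the overlap a random cue needs in order to retrieve a pattern is of order exactly $\alpha^{3/4}$, in the limit where $N$ diverges before time. This holds for parallel updates and for updates of a random fraction of the neurons, with constants that do not depend on the fraction. No local dynamics does better by more than a constant factor, even with unlimited memory: the best one has threshold $(2/9)^{1/4}\alpha^{3/4}(1+o(1))$.

When $M$ is a large constant, the mixed memories outnumber the patterns exponentially. We prove that together they attract a vanishing fraction of the state space. With probability tending to one as $N$ and then $M$ diverge, single-site dynamics takes a uniformly random configuration to the nearest pattern or inverted pattern.
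\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hopfield model and its basins}

The Hopfield model \cite{Hop} stores $M$ \emph{patterns} $\xi^1,\dots,\xi^M\in\{-1,1\}^N$, whose coordinates are independent symmetric signs, in the energy function
\[
E_{N,M}(\s)=-\frac12\sum_{\mu=1}^M m^\mu(\s)^2,\qquad m^\mu(\s)=\frac1N(\xi^\mu,\s),\qquad \s\in\{-1,1\}^N.
\]
The numbers $m^\mu(\s)$ are the \emph{overlaps}. To retrieve a pattern, one repeatedly replaces the state $\s_i$ of a neuron by
\begin{equation}\label{T}
T_i(\s)=\sign\,(J\s)_i,\qquad J=\frac1N\sum_{\mu=1}^M\xi^\mu(\xi^\mu)^{\top}-\frac MN I.
\end{equation}
A neuron whose field $(J\s)_i$ vanishes keeps its state.

The statics of the model is now well developed. Its phase diagram was predicted by Amit, Gutfreund and Sompolinsky \cite{AGSb}, and its free energy has recently been determined at all loads and temperatures \cite{Ali}. The energy has many local minima besides the patterns \cite{AGSa}. Gayrard \cite{Gay} constructed a large family of them, the \emph{mixed memories}, proved that they are fixed points for $M$ up to order $N/\ln N$, and located their energies between $-\frac12$ and about $-\frac1\pi$. Her motivation is that these states compete with the patterns during retrieval. The outcome of that competition depends on the basins of attraction, which are the subject of this paper.

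The usual measure of a basin is the \emph{critical overlap}, the smallest overlap $b$ that a randomly corrupted copy of a pattern must have for the pattern to be retrieved. McEliece \emph{et al.}~\cite{MPRV} analysed retrieval in one step, and Burshtein \cite{Bur} proved that any fixed $b>0$ suffices when $M$ is below $N/(2\ln N)$. At small linear load $M=\alpha N$, Koml\'os and Paturi \cite{KP} proved that a Hamming ball of radius proportional to $N$ is attracted to a small neighbourhood of the pattern. One parallel step reaches that ball if $b\ge C\sqrt\alpha$. We know of no better rigorous upper bound on the critical overlap at linear load, and of no lower bound.

In physics the question goes back to the simulations of Forrest \cite{For} and to two theories. The exact mean-field equations of Gardner, Derrida and Mottishaw \cite{GDM} contain a retarded self-interaction, and are solved either for a few steps or numerically; see \cite{Cla,HK} for recent work. The approximation of Amari and Maginu \cite{AM} closes on two variables. Expanded at small load, it gives a critical overlap of order $\alpha$. We show that the true order is $\alpha^{3/4}$.

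\subsection{Main results}

\subsubsection{The critical overlap}

Let $M/N\to\alpha>0$. A \emph{cue of overlap} $b\in(0,1)$ is a configuration $\s(0)$ such that the products $\xi^1_i\s_i(0)$ are i.i.d.\ signs of mean $b$, independent of the patterns. Given $\delta\in(0,1]$, one step of the \emph{$\delta$-dynamics} selects each neuron independently with probability $\delta$ and applies \eqref{T} to the selected neurons. Thus $\delta=1$ is parallel dynamics, small $\delta$ models asynchronous dynamics, and $\delta t$ counts the updates per neuron after $t$ steps. For every $t$ the limits in probability
\[
m_t=\lim_{N\to\infty}m^1(\s(t)),\qquad E_t=\lim_{N\to\infty}E_{N,M}(\s(t))
\]
exist and are deterministic, and $\max_{\mu\ge2}|m^\mu(\s(t))|\to0$ (Section \ref{S2}). Set
\[
\kappa_*=(2/9)^{1/4}=0.686\dots
\]

\begin{theorem}[The critical overlap is of order $\alpha^{3/4}$]\label{main}
There are absolute constants $K,C,\alpha_0>0$, and for each $\kappa<\kappa_*$ a constant $\alpha_0(\kappa)>0$, such that the following holds for all $\delta\in(0,1]$.
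\begin{enumerate}
\item[(i)] If $\alpha\le\alpha_0$ and $b\ge K\alpha^{3/4}$, then
\[
m_t\ge1-C\alpha\quad\text{whenever}\quad \delta t\ge C\bigl(\alpha b^{-2}+\ln(1/\alpha)\bigr).
\]
\item[(ii)] If $\alpha\le\alpha_0(\kappa)$ and $b\le\kappa\alpha^{3/4}$, then $|m_t|\le\alpha^{1/4}$ for all $t$, and $|E_t+\frac1\pi|\le C\sqrt\alpha$ for all large $t$.
\end{enumerate}
\end{theorem}

Below the threshold the dynamics therefore stalls near the top of the energy band of the mixed memories, in a state whose overlaps with all patterns are small.

\begin{remark}
The limit $N\to\infty$ is taken first, as in \cite{GDM,AM}. For $\delta=1$ and small $\alpha$, the state reached in (i) lies in the ball of \cite{KP}, so with high probability it stays near the pattern forever. Assertion (ii) says nothing about times that diverge with $N$. Although the constants are uniform in $\delta$, the theorem does not cover $\delta$ of order $1/N$. We do not determine the best constant $K$.
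\end{remark}

\subsubsection{The best local dynamics}

The obstruction in (ii) is not specific to the rule \eqref{T}. A \emph{local dynamics} produces vectors $u^t\in\R^N$ by
\begin{equation}\label{local}
u^t_i=f_t\bigl(\s_i(0),\omega^0_i,\dots,\omega^t_i,(Ju^0)_i,\dots,(Ju^{t-1})_i\bigr),\qquad t\ge0,
\end{equation}
where the $\omega^t_i$ are independent uniform variables on $[0,1]$. Each neuron may thus have an analogue state, use noise, and remember every field it has received. Let $Z$ be a standard Gaussian variable and $\varsigma$ an independent sign of mean $b$, and define
\[
\psi_b(\gamma)=\E\tanh\bigl(\gamma+\sqrt\gamma Z+\varsigma\tanh^{-1}b\bigr),\qquad
\Psi_b(\gamma)=(1+\gamma)^2\psi_b(\gamma)-\gamma(1+\gamma).
\]
Let $\gamma_*$ be the smallest positive solution of $\Psi_b(\gamma)=\alpha\gamma$. If there is none, set $\gamma_*=\infty$ and $\psi_b(\infty)=1$.

\begin{theorem}[Optimal retrieval]\label{opt}
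Let $m_*(\alpha,b)$ be the supremum of $\lim_N|m^1(u^t)|$ over all $t$ and all local dynamics with Lipschitz rules such that $\lim_N N^{-1}\|u^t\|^2\le1$. For all $\alpha>0$ and $b\in(0,1)$,
\[
m_*(\alpha,b)=\psi_b(\gamma_*)^{1/2}.
\]
For fixed $\kappa\ne\kappa_*$ and small enough $\alpha$, we have $m_*\le\alpha^{1/4}$ if $\kappa<\kappa_*$ and $b\le\kappa\alpha^{3/4}$, while $m_*=1$ if $\kappa>\kappa_*$ and $b\ge\kappa\alpha^{3/4}$.
\end{theorem}

This theorem adapts to our setting the optimality of Bayesian message passing among first-order methods \cite{CMW,MW,DLM}. Bayesian neurons with memory were proposed for the Hopfield model in \cite{MR}. We give a short direct proof.

\begin{remark}
Multiplication by a polynomial in $J$ takes finitely many local steps. By uniform approximation, the upper bound for Lipschitz rules persists when $J$ is replaced by a continuous function of $J$. The ``dreaming'' couplings of \cite{FAB} are of this form, so they cannot improve the exponent.
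\end{remark}

\subsubsection{Mixed memories have small basins}

Now let $M$ be fixed. We use the single-site dynamics considered in \cite{Gay}, which at each step applies \eqref{T} to one uniformly chosen neuron. The symmetric mixed memories alone give about $3^M/2$ fixed points, against the $2M$ configurations $\pm\xi^\mu$.

\begin{theorem}[Convergence to the nearest pattern]\label{near}
Let $\s(0)$ be uniform on $\{-1,1\}^N$ and independent of the patterns. Let $p_{N,M}$ be the probability that the single-site dynamics is eventually constant and equal to the element of $\{\pm\xi^1,\dots,\pm\xi^M\}$ closest to $\s(0)$ in Hamming distance. Then
\[
\lim_{M\to\infty}\liminf_{N\to\infty}p_{N,M}=1.
\]
\end{theorem}

This bounds the total basin of all spurious memories, whether or not they belong to the family constructed in \cite{Gay}.

One mechanism underlies Theorems \ref{main} and \ref{near}. Let $x$ be the ratio of the signal of one pattern to the crosstalk of the others, so that $x=b/\sqrt\alpha$ for a cue. To first order the sign function amplifies both by the same factor, and the net gain per update is only $x^3/3$. At linear load the crosstalk also adapts to the disorder, which costs a term of order $x\sqrt\alpha$. The two balance at $x\asymp\alpha^{1/4}$. A similar balance governs gradient descent in tensor PCA \cite{BGJ}.

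The difficulty is that retrieval then takes up to order $\alpha^{-1/2}$ updates per neuron, and that the self-interaction has size $\sqrt\alpha$, much larger than the gain $\alpha^{3/4}$. We handle it in three steps. The response function is nonnegative, which lets us bound it by the Green function of a Markov chain. The crosstalk rotates at a speed bounded below, which decorrelates a neuron near its threshold from its own past. The resulting nonlocal inequality for $x$ obeys a comparison principle.

Section \ref{S2} sets up the mean-field limit. Theorems \ref{opt}, \ref{main} and \ref{near} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Unless otherwise stated, $c$, $C$ and the constants implicit in $O(\cdot)$ and $\asymp$ are absolute. Throughout,
\[
\eps=\sqrt\alpha,\qquad \Phi(x)=\E\sign(x+Z)=\sqrt{2/\pi}\int_0^xe^{-y^2/2}dy.
\]
The series $\Phi(x)/\Phi'(x)=\sum_{k\ge0}x^{2k+1}/(2k+1)!!$ gives
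\begin{equation}\label{cubic}
\Phi(x)\ge(x+x^3/3)\,\Phi'(x),\qquad x\ge0.
\end{equation}

\section{Preparatory tools}\label{S2}

\subsection{The single-neuron process}

We write the equations of \cite{GDM} in terms of one bounded operator. The form is suggested by the Fock-space model of the Marchenko--Pastur law, and is close to the formalism of \cite{Yan}.

Let $(\xi,\s^0,\omega)$ have the law of $(\xi^1_i,\s_i(0),\omega_i)$. In this section the signs $\xi^1_i$ may be i.i.d.\ with any law. Let $\FF_0$ be generated by $(\xi,\s^0,\omega)$ and an independent copy $\tilde\omega$ of $\omega$. Put $H_{-1}=\{0\}$ and $H_k=L^2(\FF_k)$. Recursively, define $V$ on $H_k\ominus H_{k-1}$ as an isonormal Gaussian process independent of $\FF_k$, and let $\FF_{k+1}$ be generated by $\FF_k$ and $VH_k$. Then $V$ extends to an isometry of $H=\overline{\bigcup_kH_k}$ into itself. Its range $\GG$ is a centred Gaussian space independent of $\FF_0$, and $P=VV^*$ is the orthogonal projection onto $\GG$. Define
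\[
A=P+\eps V,\qquad \mathsf JU=\ip\xi U\xi+AU+\eps V^*U.
\]
The \emph{single-neuron process} associated with \eqref{local} is
\[
U^t=f_t(\s^0,\omega^0,\dots,\omega^t,h^0,\dots,h^{t-1}),\qquad h^t=\mathsf JU^t.
\]
We write $m_t=\ip\xi{U^t}$, $\eta^t=AU^t$, $\theta^t=m_t\xi+\eta^t$ and $S_t=\operatorname{span}(U^0,\dots,U^t)$, with $S_{-1}=\{0\}$.

We claim that $U^t$ is measurable with respect to $\FF_0$ and $VS_{t-1}$. This is clear for $t=0$. If it holds up to time $t$, then $U^t$ is independent of $\GG\ominus VS_{t-1}$, so
\begin{equation}\label{causal}
PU^t\in VS_{t-1},\qquad V^*U^t\in S_{t-1},
\end{equation}
and the claim follows for $t+1$. In particular $V^*$ is nilpotent on $S_t$, and $A=V(V^*+\eps)$ maps $S_t$ bijectively onto $VS_t=\operatorname{span}(\eta^0,\dots,\eta^t)$. Since $h^t-\theta^t\in S_{t-1}$, we can also write
\begin{equation}\label{phi}
U^t=\phi_t(\s^0,\omega,\theta^0,\dots,\theta^{t-1}).
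\end{equation}

Suppose that the $U^t$ are linearly independent. Then so are the $\eta^t$. Define $G$ by $PU^t=\sum_{s<t}G_{ts}\eta^s$, and let $R=(I-G)^{-1}=\sum_kG^k$. Then
\begin{equation}\label{field}
\eta^t=\eps\sum_{s\le t}R_{ts}VU^s,\qquad h^t=\theta^t+\alpha\sum_{s<t}R_{ts}U^s.
\end{equation}
Differentiating the Gaussian density shows that, for measurable $\phi$ of at most linear growth,
\begin{equation}\label{stein}
P\phi(\s^0,\omega,\theta^0,\dots,\theta^t)=\sum_{s\le t}\eta^s\,\frac{\partial}{\partial y_s}\E\phi(\s^0,\omega,\theta+y)\Big|_{y=0}.
\end{equation}

\subsection{Convergence to the single-neuron process}

Empirical laws are said to converge if they do so in probability for the Wasserstein-2 distance.

\begin{proposition}\label{limit}
Assume that each $f_t$ has at most linear growth and is almost surely continuous at its argument in the single-neuron process. Then, for each $t$, the empirical law over $i$ of $\xi^1_i$, $\s_i(0)$, $(u^s_i,(Ju^s)_i)_{s\le t}$ and finitely many of the noise variables converges to the corresponding single-neuron law. Moreover, $\max_{\mu\ge2}|m^\mu(u^t)|\to0$ in probability.
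\end{proposition}

We use the following case of the state evolution theorem of Wang, Zhong and Fan \cite[Theorem 2.4]{WZF}. It is obtained by viewing $W$, up to scaling, as an off-diagonal block of a Wigner matrix, with iterates supported alternately on the two blocks of indices.

\begin{theorem}[\cite{WZF}]\label{amp}
Let $W$ be an $N\times M'$ matrix of independent symmetric entries $\pm N^{-1/2}$, with $M'/N\to\alpha$. Let $a_i$ be i.i.d.\ bounded vectors independent of $W$, let the $F_t$ be Lipschitz, and let $R$ be lower triangular with unit diagonal. Consider
\begin{gather*}
\bar u^t_i=F_t(a_i,y^0_i,\dots,y^{t-1}_i),\qquad z^t=W^\top\bar u^t-\sum_{s<t}G_{ts}v^s,\\
v^t=\sum_{s\le t}R_{ts}z^s,\qquad y^t=Wv^t-\alpha\sum_{s\le t}R_{ts}\bar u^s.
\end{gather*}
Let $\eta$ be a centred Gaussian sequence independent of $a_1$. Assume that, up to a fixed time, $\Sigma=(\E F_s(a_1,\eta)F_t(a_1,\eta))_{s,t}$ is nonsingular, $\eta$ has covariance $\alpha R\Sigma R^\top$, and $G_{ts}=\E\,\partial_{\eta^s}F_t(a_1,\eta)$. Then, up to that time, the empirical law of $(a_i,y_i)$ converges to the law of $(a_1,\eta)$, and that of the rows of $z$ converges to $\mathcal N(0,\Sigma)$.
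\end{theorem}

\begin{proof}[Proof of Proposition \ref{limit}]
We measure vectors in $\R^N$ by $N^{-1/2}\|\cdot\|$. Recall that $\|J\|$ is bounded with probability tending to one.

Suppose first that the $f_t$ are Lipschitz and the $U^t$ linearly independent. Apply Theorem \ref{amp} with $W=N^{-1/2}(\xi^2,\dots,\xi^M)$ and $F_t=\phi_t(\s^0,\omega,(m_s\xi+y^s)_{s<t})$. Its hypotheses are \eqref{field} and \eqref{stein}. Since $R=(I-G)^{-1}$, we have $v^t=W^\top\bar u^t$. Hence
\[
J\bar u^t=m_t\xi^1+y^t+\alpha\sum_{s<t}R_{ts}\bar u^s+o(1).
\]
Comparing with \eqref{field}, we get $u^t-\bar u^t=o(1)$ by induction, and so the convergence of the empirical law. The last assertion holds because Wasserstein-2 convergence of $v^t$ implies $\|v^t\|_\infty=o(\sqrt N)$.

In general, we show by induction on $t$ that for every $\rho>0$ there are Lipschitz rules with linearly independent single-neuron states, whose states up to time $t$ are within $\rho$ of the given ones, both in $H$ and, with probability tending to one, in $\R^N$. As $J$ and $\mathsf J$ are bounded, this statement implies the proposition up to time $t$.

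Assume it for $t-1$. Choose a Lipschitz $\tilde f_t$ within $\rho/4$ of $f_t$ in $L^2$ of the limiting law of its argument. The function $(f_t-\tilde f_t)^2$ is almost surely continuous and of at most quadratic growth, so its empirical mean converges as well. Now apply the statement for $t-1$ with an accuracy that is small compared to $\rho/\operatorname{Lip}(\tilde f_t)$. Adding $\rho\tilde\omega^t/4$ to $\tilde f_t$ ensures linear independence and completes the induction.
\end{proof}

For the $\delta$-dynamics we write $\s^t$ in place of $U^t$. With $\chi^t=\mathbf 1\{\omega^t\le\delta\}$,
\begin{equation}\label{rec}
\s^{t+1}=\chi^t\tau^t+(1-\chi^t)\s^t,\qquad \tau^t=\sign h^t.
\end{equation}
Suppose that $\s^0,\dots,\s^t$ are linearly independent. Given $\FF_0$ and $\eta^0,\dots,\eta^{t-1}$, they are constants, while $h^t$ is a nondegenerate Gaussian variable. So $h^t\ne0$ almost surely and $\s^{t+1}\notin S_t$. By induction, \eqref{field}, \eqref{stein} and Proposition \ref{limit} all apply to the $\delta$-dynamics. Since $A^*A=A+\eps V^*+\alpha$, the limiting energy is
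\begin{equation}\label{energy}
E_t=-\tfrac12\bigl(\ip{\s^t}{\mathsf J\s^t}+\alpha\bigr)=-\tfrac12\bigl(m_t^2+\|\eta^t\|^2\bigr).
\end{equation}

\section{Proof of Theorem \ref{opt}}\label{S3}

Here $\xi$ is a symmetric sign. Let $B$ be an independent Brownian motion and $L_\gamma=\gamma\xi+B_\gamma$. Given $\s^0$ and $(L_u)_{u\le\gamma}$, the conditional means of $\xi$ and of $\xi-B_\gamma$ are
\[
\hat\xi_\gamma=\tanh(L_\gamma+\s^0\tanh^{-1}b)\qquad\text{and}\qquad(1+\gamma)\hat\xi_\gamma-L_\gamma.
\]
Using $\E\hat\xi_\gamma^2=\E\xi\hat\xi_\gamma$ and $\E\hat\xi_\gamma L_\gamma=\gamma$, we find that their second moments are $\psi_b(\gamma)$ and $\Psi_b(\gamma)$. Both processes are martingales, so $\psi_b$ and $\Psi_b$ are nondecreasing in $\gamma$. They are also nondecreasing in $b$, since a weaker cue is a noisy copy of a stronger one.

\begin{lemma}\label{bayes}
Every single-neuron process satisfies $m_t^2\le\psi_b(\gamma_*)\|U^t\|^2$ for all $t$. The constant cannot be improved, even among Lipschitz rules.
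\end{lemma}

\begin{proof}
Since $A:S_t\to VS_t$ is bijective, there is a unique $Y_t\in VS_t$ with
\[
\ip{Y_t}{AU}=\ip\xi U\quad\text{for all }U\in S_t.
\]
Put $\gamma_t=\|Y_t\|^2$ and $Y_{-1}=0$. The projection of $Y_t$ onto $VS_{t-1}$ is $Y_{t-1}$. Thus, by \eqref{causal}, $\ip{Y_t}{PU}=\ip{Y_{t-1}}U$ for $U\in S_t$, and the definition of $Y_t$ becomes $\eps\ip{V^*Y_t}U=\ip{\xi-Y_{t-1}}U$. Therefore
\begin{equation}\label{proj}
\alpha\gamma_t=\bigl\|\operatorname{Proj}_{S_t}(\xi-Y_{t-1})\bigr\|^2.
\end{equation}

Let $\OO_t$ be generated by $\s^0,\omega,\theta^0,\dots,\theta^{t-1}$, and let $\gamma=\gamma_{t-1}$. Write $Y_{t-1}=\sum_{s<t}w_s\eta^s$. Since $\ip{Y_{t-1}}{\eta^s}=m_s$, the variable $L=\sum_{s<t}w_s\theta^s$ equals $\gamma\xi+Y_{t-1}$. If $\gamma>0$, the variables $\theta^s-(m_s/\gamma)L$ lie in $\GG$ and are orthogonal to $Y_{t-1}$, so they are independent of $(\xi,\s^0,\omega,L)$. If $\gamma=0$, the same is true of the $\theta^s$. Hence
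\[
\bigl\|\E[\xi\mid\OO_t]\bigr\|^2=\psi_b(\gamma_{t-1}),\qquad \bigl\|\E[\xi-Y_{t-1}\mid\OO_t]\bigr\|^2=\Psi_b(\gamma_{t-1}).
\]
By \eqref{phi}, $S_t\subset L^2(\OO_t)$. So \eqref{proj} gives $\alpha\gamma_t\le\Psi_b(\gamma_{t-1})$, and $\gamma_t\le\gamma_*$ by monotonicity. The bound on $m_t$ follows from the Cauchy--Schwarz inequality.

For the converse, choose
\[
U^t=\E[\xi-Y_{t-1}\mid\OO_t]=(1+\gamma_{t-1})\tanh(L+\s^0\tanh^{-1}b)-L.
\]
This is a Lipschitz rule, because $L$ is a linear combination of earlier fields and states. Now \eqref{proj} gives $\alpha\gamma_t=\Psi_b(\gamma_{t-1})$, so $\gamma_t\uparrow\gamma_*$. At the last step, output $\E[\xi\mid\OO_t]$ divided by its norm.
\end{proof}

The lemma and Proposition \ref{limit} give the formula for $m_*$. For the asymptotics, let $k(y)=\E\tanh(\gamma+\sqrt\gamma Z+y)$. Taylor expansion of $\tanh$ gives
\[
k(0)=\gamma-\gamma^2+\tfrac53\gamma^3+O(\gamma^4),\qquad k'(0)=1+O(\gamma),\qquad k''(0)=O(\gamma),
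\]
and $k'''$ is bounded. Thus $\psi_b(\gamma)=k(0)+b^2(1+O(\gamma+b))$ for small $\gamma$ and $b$, and
\begin{equation}\label{exp}
\Psi_b(\gamma)=\bigl(b^2+\tfrac23\gamma^3\bigr)\bigl(1+O(\gamma+b)\bigr).
\end{equation}
If $b\le\kappa\alpha^{3/4}$ with $\kappa^2<\sqrt2/3=\kappa_*^2$, then \eqref{exp} gives $\Psi_b(\gamma)<\alpha\gamma$ at $\gamma=\sqrt{\alpha/2}$, for small $\alpha$. So $\gamma_*\le\sqrt{\alpha/2}$ and $\psi_b(\gamma_*)\le\sqrt\alpha$.

Let now $\kappa>\kappa_*$. By monotonicity we may take $b=\kappa\alpha^{3/4}$. Since
\[
\min_{\gamma>0}\gamma^{-1}\bigl(b^2+\tfrac23\gamma^3\bigr)=(\kappa/\kappa_*)^{4/3}\alpha,
\]
\eqref{exp} gives $\Psi_b(\gamma)>\alpha\gamma$ for small $\alpha$ on an interval $[0,\bar\gamma]$ that depends only on $\kappa$. The function $\Psi_0(\gamma)/\gamma$ is continuous and positive on $[\bar\gamma,\infty)$. It tends to $1$ at infinity, because $1-\psi_0$ decays exponentially. So it exceeds $\alpha$ on that interval when $\alpha$ is small, and $\gamma_*=\infty$. \qed

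\section{Proof of Theorem \ref{main}}\label{S4}

Multiplying $\s_i$ and all $\xi^\mu_i$ by $\xi^1_i$ preserves the overlaps, the dynamics, and the law of the other patterns. We may therefore study \eqref{rec} with $\xi\equiv1$. Throughout this section $\eps$ is small and $\Lambda=\ln(1/\eps)$. No constant depends on $\delta$ or $b$. We write $\hat U=U/\|U\|$.

\subsection{Monotonicity and first estimates}

Let $q_t=1-(1-\delta)^t$ be the probability that the neuron has been selected before time $t$, and put $\ell_t=\eps+q_t$. Let $t_0$ be the first time at which $q_t\ge\frac12$. For $t<t_0$ we have $\ell_{t+1}-\ell_t\ge\delta/2$. Hence
\begin{equation}\label{early}
\delta t_0\le2,\qquad \sum_{t<t_0}\delta/\ell_{t+1}\le C\Lambda.
\end{equation}
Set $d_t=\sqrt\eps$ for $t<t_0$ and $d_t=\eps$ for $t\ge t_0$, so that $\eps\sqrt{q_t}\le2d_t\ell_t$.

We split the crosstalk as $\eta^t=z^t+\eps V\tilde\s^t$, where
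\[
g=V\s^0,\qquad z^t=P\s^t+\eps(1-q_t)g,\qquad \tilde\s^t=\s^t-(1-q_t)\s^0.
\]
Since $\chi^t$ is independent of $(\s^t,\tau^t,\GG)$,
\begin{equation}\label{mz}
m_{t+1}=(1-\delta)m_t+\delta\,\E\tau^t,\qquad z^{t+1}=(1-\delta)z^t+\delta P\tau^t.
\end{equation}
The vector $P\s^t$ satisfies the same recursion as $z^t$, starting from $0$. So $\|V^*\s^t\|=\|P\s^t\|\le q_t$. Distinguishing whether the neuron has been selected gives $\|\tilde\s^t\|^2\le(1-q_t)q_t^2+q_t(2-q_t)^2\le4q_t$. Consequently
\begin{equation}\label{close}
\|\eta^t-z^t\|\le2\eps\sqrt{q_t},\qquad \|h^t-m_t-z^t\|\le3\eps\sqrt{q_t}.
\end{equation}
We use the notation
\[
n_t=\|z^t\|,\qquad \nu_t=\|\eta^t\|,\qquad x_t=m_t/n_t,\qquad y_t=m_t/\nu_t,\qquad r_t=(m_t^2+n_t^2)^{1/2},
\]
allowing $x_t=\pm\infty$. Note that $n_t,\nu_t\le\ell_t$ and $x_0=b/\eps$.

\begin{lemma}[Monotonicity]\label{mono}
The entries of $G$ and $R$ are nonnegative. For fixed $\chi$, the variables $\s^t$ and $\tau^t$ are nondecreasing functions of $\s^0$ and of the $\theta^s$. Moreover, $P\tau^t$ is a nonnegative combination of $\eta^0,\dots,\eta^t$.
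\end{lemma}

\begin{lemma}\label{crude}
For all $t$ we have $r_t\ge\ell_t/4$, and
\[
\E\tau^t=\Phi(x_t)+O(\eps^{1/6}),\qquad \|P\tau^t\|=\Phi'(x_t)+O(\eps^{1/6}).
\]
\end{lemma}

\begin{lemma}[A ratio of order one suffices]\label{finish}
Let $x_*\in(0,1]$, and let $\eps$ be small in terms of $x_*$. If $x_t\ge x_*$, then $m_s\ge1-C\alpha$ whenever $\delta(s-t)\ge C(x_*)\Lambda$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mono}]
Suppose that $\s^0,\dots,\s^t$ are nondecreasing. By \eqref{stein}, the rows of $G$ up to $t$ are nonnegative, and hence so are those of $R=\sum_kG^k$. By \eqref{field} and \eqref{rec}, $h^t$, $\tau^t$ and $\s^{t+1}$ are nondecreasing. The last assertion is \eqref{stein} applied to $\tau^t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{crude}]
We show by induction that $r_t\ge\eps(1-q_t)+q_t/3$, which is at least $\ell_t/4$. This holds for $t=0$. Assume it for $t$, and let $w=(m_t+z^t)/r_t$. By \eqref{close}, $\|h^t/r_t-w\|\le Cd_t$. Testing \eqref{mz} against the unit vector $w$ gives
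\begin{equation}\label{r}
r_{t+1}\ge(1-\delta)r_t+\delta\ip{\tau^t}w\ge(1-\delta)r_t+\delta\bigl(\E|w|-Cd_t\bigr).
\end{equation}
Since $\E|w|\ge\max(|m_t|,\sqrt{2/\pi}\,n_t)/r_t>\frac12$, the induction continues.

The variable $w$ is Gaussian, possibly degenerate, with $\E w^2=1$. So $\P(|w|\le u)\le Cu$. Taking $u=\eps^{1/3}$ and using Chebyshev's inequality, we get $\P(\tau^t\ne\sign w)\le C\eps^{1/3}$. It remains to note that $\E\sign w=\Phi(x_t)$ and $\|P\sign w\|=\Phi'(x_t)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{finish}]
Let $X$ be a large absolute constant. Suppose that $x_s\ge x$ with $x\in[x_*,X]$, and put $x'=x+x_*^3/6$. By Lemma \ref{crude} and \eqref{cubic},
\[
\E\tau^s-x'\|P\tau^s\|\ge\Phi(x)-x'\Phi'(x)-CX\eps^{1/6}\ge c':=x_*^3\Phi'(X)/12.
\]
By \eqref{mz}, for $v\in\{x,x'\}$,
\[
m_{s+1}-vn_{s+1}\ge(1-\delta)(m_s-vn_s)+\delta c'.
\]
With $v=x$ this shows that the inequality $x_s\ge x$ persists. With $v=x'$ it shows that the level $x'$ is reached within $C(x_*)/\delta$ steps. Repeating this a bounded number of times, we get $x_s\ge X$ for all $s\ge t+C(x_*)/\delta$. After $C/\delta$ further steps, Lemma \ref{crude} and \eqref{mz} give $m_s\ge\frac12$ and $n_s\le3\Phi'(X)$ at all later times.

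From then on, \eqref{close} gives $p_s:=\P(\tau^s=-1)\le4(n_s+3\eps)^2$. By H\"older's inequality,
\[
\|P\tau^s\|=\|P(1-\tau^s)\|\le Cp_s^{3/4}\le\tfrac12(n_s+3\eps),
\]
provided $X$ is large. By \eqref{mz}, after $C\Lambda/\delta$ steps we have $n_s\le4\eps$, and so $p_s\le C\alpha$. After $C\Lambda/\delta$ more steps, $1-m_s\le C\alpha$.
\end{proof}

\subsection{Growth of a small signal}

The core of the proof is the following statement.

\begin{proposition}\label{escape}
There are absolute constants $x_*\in(0,1]$ and $K$ such that, for small $\eps$, if $x_0\ge K\sqrt\eps$, then $x_t\ge x_*$ for some $t$ with $\delta t\le C(1+x_0^{-2})$.
\end{proposition}

In this subsection $c$ and $C$ do not depend on $x_*$ or $K$. We choose $x_*$ small, then $K$ large, then $\eps$ small. Call $t$ \emph{regular} if
\[
\delta t\le x_*/\eps,\qquad\text{and}\qquad \sqrt\eps\le x_s\le x_*,\quad\|\hat z^s-g\|\le\tfrac14\quad\text{for all }s\le t.
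\]
Put $a_t=\ip{\eta^t}g$. At a regular time, Lemma \ref{crude} and \eqref{close} give
\begin{equation}\label{reg}
n_t\asymp\nu_t\asymp a_t\asymp\ell_t,\qquad y_t=x_t(1+O(d_t)),\qquad \|\hat\eta^t-\hat z^t\|\le Cd_t.
\end{equation}
We need four lemmata. In each of them $t$ is regular.

\begin{lemma}[Response function]\label{green}
We have
\begin{equation}\label{R}
\sum_{s<t_0}R_{ts}\le\frac{C\ell_t}\eps,\qquad \sum_{s<t_0}R_{ts}q_s\le C\ell_t\Lambda,\qquad \sum_{s\in I}R_{ts}\le C(1+\delta|I|)
\end{equation}
for every interval $I\subset[t_0,t]$. Consequently, for an absolute constant $C_1$,
\begin{equation}\label{W}
W_t:=\alpha\sum_{s<t}R_{ts}\le C_1\eps\nu_t,\qquad \alpha\sum_{s<t}R_{ts}q_s\le Cx_*\eps\nu_t.
\end{equation}
\end{lemma}

\begin{lemma}[Leading terms]\label{lead}
We have $\E\tau^t=\Phi(y_t)+O(\eps)$ and $P\tau^t=\beta_t\hat\eta^t+\zeta^t$, where $\beta_t=\Phi'(y_t)+O(\eps)$ and $\|\zeta^t\|\le Cx_*\eps$.
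\end{lemma}

\begin{lemma}[Rotation of the crosstalk]\label{rot}
We have $n_{t+1}\asymp\ell_{t+1}$ and $\|\hat z^{t+1}-g\|\le Cx_*$. Moreover, $\|\hat z^t-\hat z^s\|\ge c\eps\delta(t-s)$ for $t_0\le s\le t$.
\end{lemma}

\begin{lemma}[Self-interaction]\label{self}
If $t\ge t_0$, then
\[
\E\tau^t\ge\Phi(y_t)-C\eps^2\Lambda-C\eps\,\Xi_t,\qquad\text{where}\quad \Xi_t=\sum_{t_0\le s<t}\frac{\delta\,(x_t-x_s)_+}{1+\delta(t-s)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{green}]
Let $s\le t$. The variable $\s^s$ is nondecreasing in $\s^0$, which is independent of $(\chi,\theta)$. Hence $\E\s^s\s^0\ge bm_s\ge0$, and
\[
a_s=\eps\,\E\s^s\s^0+\sum_{j<s}G_{sj}a_j\ge\sum_{j<s}G_{sj}a_j.
\]
By Lemma \ref{mono}, the numbers $G_{sj}a_j/a_s$ are therefore the transition probabilities of a killed, strictly decreasing Markov chain on $\{0,\dots,t\}$. Started at $t$, it visits $s$ with probability $R_{ts}a_s/a_t$.

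We have $P\s^s=\sum_{i<s}\delta(1-\delta)^{s-1-i}P\tau^i$, and $P\tau^i$ is a nonnegative combination of $\eta^0,\dots,\eta^i$. So for every integer $k\ge0$,
\[
\sum_{s-k\le j<s}G_{sj}a_j\le\delta\sum_{s-k\le i<s}\ip{P\tau^i}g\le\delta k.
\]
Fix $u\le v\le t$, and take $k=\lfloor c\ell_u/\delta\rfloor$ with $c$ small. From any $s\ge u$, the probability of a jump of length at most $k$ is then at most $\frac12$. Any $k+1$ consecutive integers in $[u,t]$ thus receive at most two visits on average. It follows that
\[
\sum_{s=u}^vR_{ts}\le C\frac{\ell_t}{\ell_u}\Bigl(1+\frac{\delta(v-u)}{\ell_u}\Bigr).
\]
This gives the third bound in \eqref{R}. For the first two, split the times $s<t_0$, $s\le t$, into at most $C\Lambda$ intervals $[u,v]$ on which $2^j\eps\le\ell_s<2^{j+1}\eps$. On such an interval $\delta(v-u)\le2\ell_u$, so the sum of the $R_{ts}$ is at most $C\ell_t/(2^j\eps)$. Summing over $j$ proves \eqref{R}. Then \eqref{W} follows from $\delta t\le x_*/\eps$ and $\eps\Lambda\le x_*$.
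\end{proof}

\begin{proof}[Proof of Lemma \ref{lead}]
Suppose that $|h^t-\theta^t-a|\le B$, where $a$ and $B$ are $\FF_0$-measurable. Let $\varphi$ be the constant $1$ or a unit vector of $\GG$. Given $\FF_0$, the signs of $h^t$ and $\theta^t+a$ can differ only if $\hat\eta^t$ lies in an interval of length $2B/\nu_t$. Since $\E[|\varphi|\mid\hat\eta^t=y]\le1+|y|$,
\[
\bigl|\ip{\tau^t-\sign(\theta^t+a)}\varphi\bigr|\le C\,\E B/\nu_t.
\]
By \eqref{field} we may take $a=0$ and $B=W_t$. This gives the estimates on $\E\tau^t$ and on $\beta_t=\ip{\tau^t}{\hat\eta^t}$. We may also take
\[
a=W_t\s^0,\qquad B=2\alpha\sum_{s<t}R_{ts}\mathbf 1\{\chi^j=1\text{ for some }j<s\}.
\]
As $P\sign(\theta^t+a)$ is a multiple of $\eta^t$, the second bound in \eqref{W} gives the estimate on $\zeta^t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rot}]
For $j\le t$, Lemma \ref{lead} and \eqref{mz} give $z^{j+1}=k_j(\hat z^j+D^j)$, where
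\[
k_j=(1-\delta)n_j+\delta\beta_j\frac{n_j}{\nu_j}\asymp\ell_{j+1},\qquad D^j=\frac\delta{k_j}\Bigl(\frac{\eps\beta_j}{\nu_j}V\tilde\s^j+\zeta^j\Bigr).
\]
We have $\|D^j\|\le C\delta d_j/\ell_{j+1}\le C\sqrt\eps$. Thus $n_{t+1}\asymp\ell_{t+1}$, and by \eqref{early},
\[
\|\hat z^{t+1}-g\|\le C\sum_{j\le t}\|D^j\|\le C\sqrt\eps\,\Lambda+C\eps\delta(t+1)\le Cx_*.
\]
The same bound holds at earlier times.

For the lower bound, consider the unit vector $g'=V\sign g$. It is orthogonal to $g$, since $\E[\s^0\sign g]=0$. For $j\le t$ we now know that $\|h^j/\nu_j-g\|\le Cx_*$. If $x_*$ is small, this implies $\E[\tau^j\sign g]\ge\frac12$. Hence, for $t_0\le j\le t$,
\[
\ip{V\tilde\s^j}{g'}=\E[\s^j\sign g]\ge q_j/2\ge\tfrac14.
\]
Since $\|\zeta^j\|\le Cx_*\eps$, we obtain $\ip{D^j}{g'}\ge c\delta\eps$. Finally,
\[
\ip{\hat z^{j+1}-\hat z^j}{g'}\ge\ip{D^j}{g'}-|\ip{\hat z^{j+1}}{g'}|\,\|D^j\|\ge(c-Cx_*)\delta\eps.
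\]
Summing over $s\le j<t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{self}]
The self-interaction can change the sign of the field only on the event $\mathcal A=\{|\theta^t|\le C_1\eps\nu_t\}$. On this event we bound it below by a variable independent of $\theta^t$.

For $s<t$, let $\varrho_s=\ip{\hat\eta^s}{\hat\eta^t}\in[0,1)$, and define
\[
Z_s=\theta^s/\nu_s-\varrho_s\theta^t/\nu_t,\qquad \underline\tau^s=\sign(Z_s-2C_1\eps).
\]
Define $\underline\s^s$ by the recursion \eqref{rec} with $\underline\tau$ in place of $\tau$, starting from $\s^0$. Put
\[
Q=\frac\alpha{\nu_t}\sum_{s<t}R_{ts}\underline\s^s.
\]
Then $|Q|\le C_1\eps$, and $Q$ is independent of $\theta^t$. On $\mathcal A$, \eqref{W} at time $s$ gives $h^s/\nu_s\ge Z_s-2C_1\eps$. So $\tau^s\ge\underline\tau^s$ and $\s^s\ge\underline\s^s$ for all $s<t$. Since $R\ge0$, we get $h^t/\nu_t\ge\theta^t/\nu_t+Q$ on $\mathcal A$. Outside $\mathcal A$, both sides have the sign of $\theta^t$. Therefore
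\begin{equation}\label{Q}
\E\tau^t\ge\E\,\Phi(y_t+Q)\ge\Phi(y_t)+\Phi'(y_t)\,\E Q-C\eps^2.
\end{equation}

Dropping the contribution of $\E\s^0=b>0$, we have
\[
\E Q\ge\frac\alpha{\nu_t}\sum_{j<t}w_j\,\E\underline\tau^j,\qquad w_j=\sum_{j<s<t}R_{ts}\,\delta(1-\delta)^{s-1-j}.
\]
Apply \eqref{R} to intervals of length $\lceil1/\delta\rceil$. This gives $w_j\le C\delta$ for $j\ge t_0$, and
\[
\sum_{j<t_0}w_j\le\sum_{s<t_0}R_{ts}q_s+\sum_{t_0\le s<t}R_{ts}(1-\delta)^{s-t_0}\le C\Lambda.
\]
For $j<t_0$ we simply use $\E\underline\tau^j\ge-1$. Let $t_0\le j<t$. By \eqref{reg}, the Gaussian variable $Z_j-2C_1\eps$ has mean at least $-(x_t-x_j)_+-C\eps$. By Lemma \ref{rot} and \eqref{reg}, its standard deviation is
\[
(1-\varrho_j^2)^{1/2}\ge\|\hat\eta^t-\hat\eta^j\|/\sqrt2\ge c\eps\delta(t-j)-C\eps.
\]
Hence
\[
\E\underline\tau^j\ge-C\,\frac{(x_t-x_j)_++\eps}{\eps(1+\delta(t-j))},
\]
the inequality being trivial when $\delta(t-j)$ is bounded. Since $\sum_{j<t}\delta/(1+\delta(t-j))\le C\Lambda$ and $\nu_t\asymp1$, we conclude that $\E Q\ge-C\eps^2\Lambda-C\eps\,\Xi_t$. Now use \eqref{Q}.
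\end{proof}

\begin{proof}[Proof of Proposition \ref{escape}]
We may assume that $x_0<x_*$. At a regular time, \eqref{mz} gives
\begin{equation}\label{inc}
x_{t+1}-x_t\ge\frac\delta{n_{t+1}}\,I_t,\qquad I_t=\E\tau^t-x_t\|P\tau^t\|.
\end{equation}
If $t<t_0$, Lemma \ref{lead}, \eqref{cubic} and \eqref{reg} give
\begin{equation}\label{I1}
I_t\ge-|y_t-x_t|-C\eps\ge-C\sqrt\eps\,x_t.
\end{equation}
If $t\ge t_0$, we use in addition Lemma \ref{self} and $\eps\Lambda\le x_t$. For an absolute constant $c_0\in(0,1]$, we get
\begin{equation}\label{I2}
I_t\ge c_0x_t^3-C\eps x_t-C\eps\,\Xi_t.
\end{equation}

Define a barrier by $\ux_t=x_0/2$ for $t\le t_0$, and $\ux_{t+1}=\ux_t+\frac14c_0\delta\ux_t^3$ for $t\ge t_0$. Let $T$ be the first time at which $\ux_t\ge1$. Between $t_0$ and $T$, each step decreases $\ux_t^{-2}$ by at least $c_0\delta/4$. So
\[
\delta T\le C(1+x_0^{-2})\le x_*/\eps
\]
if $K$ is large. Suppose that $x_t<x_*$ for all $t\le T$. We show by induction that every $t\le T$ is regular and satisfies $x_t\ge\ux_t$. For $t=T$ this is a contradiction.

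The claim holds for $t=0$. Assume it up to time $t<T$. By Lemma \ref{rot}, $\|\hat z^{t+1}-g\|\le\frac14$, so it is enough to prove that $x_{t+1}\ge\ux_{t+1}$. If $t<t_0$, then \eqref{inc}, \eqref{I1} and \eqref{early} give
\[
x_{t+1}\ge x_0\prod_{s\le t}\bigl(1-C\sqrt\eps\,\delta/\ell_{s+1}\bigr)\ge x_0/2.
\]
If $t\ge t_0$, put $\Delta=x_t-\ux_t\ge0$. By the induction hypothesis,
\[
x_t-x_s\le\Delta+\ux_t-\ux_s\le\Delta+\min\{\ux_t,\ \ux_t^3\,\delta(t-s)\}.
\]
Split the sum defining $\Xi_t$ at $\delta(t-s)=\ux_t^{-2}$, and recall that $\delta t\le1/\eps$. This gives
\[
\Xi_t\le C\Lambda\Delta+C\ux_t\ln(\ux_t^2/\eps).
\]
As $\ux_t^2/\eps\ge K^2/4$, the quantity $\eps\ux_t\ln(\ux_t^2/\eps)$ is an arbitrarily small multiple of $\ux_t^3$ when $K$ is large. So \eqref{I2} yields $I_t\ge\frac12c_0\ux_t^3-C\eps\Lambda\Delta$. Since $c\le n_{t+1}\le2$, \eqref{inc} gives
\[
x_{t+1}\ge\ux_t+\tfrac14c_0\delta\ux_t^3+(1-C\eps\Lambda)\Delta\ge\ux_{t+1}.\qedhere
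\]
\end{proof}

\subsection{Conclusion of the proof}

Since $x_0=b/\eps$, assertion (i) follows from Proposition \ref{escape} and Lemma \ref{finish}.

In (ii), the bound $|m_t|\le\alpha^{1/4}$ follows from Lemma \ref{bayes}, which holds for every single-neuron process, and from the bound $\psi_b(\gamma_*)\le\sqrt\alpha$ of Section \ref{S3}. For $t\ge t_0$ we then have $m_t^2\le\eps$ and $r_t\ge\frac18$, so $n_t/r_t\ge1-C\eps$. Thus $\E|w|\ge\sqrt{2/\pi}-C\eps$ in \eqref{r}, and $\liminf_tr_t\ge\sqrt{2/\pi}-C\eps$. On the other hand, $|\s^t|=1$ implies $\|P\s^t\|\le\E|Z|=\sqrt{2/\pi}$. By \eqref{close} and \eqref{energy}, $E_t=-1/\pi+O(\eps)$ for all large $t$. \qed

\section{Proof of Theorem \ref{near}}\label{S5}

\subsection{Reduction to a deterministic flow}

As in \cite{Gay}, we group the neurons according to the value of $\xi_i=(\xi^\mu_i)_\mu$. Let $\zeta$ be uniform on $\{-1,1\}^M$. For $w\in\R^M$, set
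\[
\DD(w)=\bigl\{\E[\zeta f(\zeta)]:\ |f|\le1,\ f(\zeta)=\sign(\zeta,w)\text{ whenever }(\zeta,w)\ne0\bigr\}.
\]
A \emph{trajectory} is a Lipschitz path with $\dot w\in\DD(w)$ almost everywhere. Note that $\DD(\rho w)=\DD(w)$ for $\rho>0$. By symmetry we may always relabel the coordinates and change their signs so that $w_1(0)=\max_\mu|w_\mu(0)|$. With this convention, put $\Gamma(w)=w_1-\sum_{\mu\ge2}|w_\mu|$.

\begin{proposition}\label{flow}
Let $Z$ be a standard Gaussian vector in $\R^M$. With probability tending to one as $M\to\infty$, every trajectory started at $Z$ satisfies $\Gamma(w(s))\to\infty$ as $s\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{near}]
Fix $M$, and write $m=(m^\mu)_\mu$. Consider
\[
w^N(s)=\sqrt N\,m\bigl(\s(\lfloor s\sqrt N\rfloor)\bigr).
\]
Then $w^N(0)$ converges in law to $Z$. One update changes $w^N$ by $O_M(N^{-1/2})$, with conditional mean
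\[
N^{-1/2}\Bigl(\frac1N\sum_i\xi_iT_i(\s)-m(\s)\Bigr).
\]
On bounded intervals of $s$, the process is therefore tight, its martingale part vanishes, and $m(\s)\to0$. The empirical law of the $\xi_i$ tends to the law of $\zeta$, and $T_i(\s)=\sign(\xi_i,w^N)$ whenever $|(\xi_i,w^N)|>M/\sqrt N$. Since $\DD$ is upper semicontinuous with compact convex values, every limit point of $w^N$ is almost surely a trajectory.

Along any convergent subsequence, Proposition \ref{flow} thus provides $S<\infty$ such that $\Gamma(w^N(S))>1$ with probability at least $1-o_M(1)$ for large $N$. Here $\xi^1$ is, after relabelling, the nearest signed pattern. Condition on the patterns and on the history up to that time, and call the current state $\bar\s$.

Consider the auxiliary process that sets every subsequently selected neuron $i$ to $\xi^1_i$. By Hoeffding's inequality for sampling without replacement, with probability tending to one its overlap vector after $j$ distinct selections is
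\[
\Bigl(1-\frac jN\Bigr)m(\bar\s)+\frac jN\,m(\xi^1)+O_M\Bigl(\frac{\sqrt j\,\ln N}N\Bigr)\qquad\text{for all }j\le N.
\]
The function $\Gamma$ is concave, $\Gamma(m(\bar\s))>N^{-1/2}$, and $\Gamma(m(\xi^1))\to1$ in probability. The error term is $o(N^{-1/2}+j/N)$, uniformly in $j$. So $\Gamma(m)>M/N$ along the whole auxiliary process. But $\Gamma(m(\s))>M/N$ implies $T_i(\s)=\xi^1_i$ for all $i$. Hence the dynamics coincides with the auxiliary process, which ends at $\xi^1$.
\end{proof}

\subsection{Proof of Proposition \ref{flow}}

The field $\DD$ is discontinuous, and it has many invariant rays, among them those of the mixed memories. We first solve a smooth approximation. We then show that its solution avoids the points where the approximation fails, which are those whose coordinates lie near a common lattice. Throughout, $M$ is large.

\smallskip\noindent\textbf{Step 1: a smooth field.}
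Let $\Omega$ be the set of $y\in\R^M$ with $\|y\|\le3$ that have at least $M/4$ coordinates with $\sqrt M|y_\mu|\in[\frac1{10},3]$. Let $\theta_0=\sqrt M/3$ and $\varphi(\theta)=\prod_\nu\cos(\theta y_\nu)$, and let $\varphi_\mu$ be the same product without the factor $\mu$. For $y\in\Omega$ and $0\le\theta\le\theta_0$, the product with at most two factors removed has modulus at most $e^{-c\theta^2}$. Define
\[
\lambda(y)=\frac2\pi\int_0^{\theta_0}\varphi\,d\theta,\qquad v_\mu(y)=\frac2\pi\int_0^{\theta_0}\bigl[\sin(\theta y_\mu)-\theta y_\mu\cos(\theta y_\mu)\bigr]\varphi_\mu\,\frac{d\theta}\theta.
\]
On $\Omega$ we have $|\partial_\mu v_\mu|\le Cy_\mu^2$, $|\partial_\nu v_\mu|\le C|y_\mu|^3|y_\nu|$ for $\nu\ne\mu$, and $|\partial_\nu\lambda|\le C|y_\nu|$. Thus $\|\nabla v\|$, $|\operatorname{div}v|$ and $\|\nabla\lambda\|$ are at most $C$. Since $\sin x-x\cos x=\frac13x^3\cos x+O(|x|^5)$ on $\R$,
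\begin{equation}\label{v}
v_\mu(y)=k(y)y_\mu^3+O(|y_\mu|^5),\qquad k(y)=\frac2{3\pi}\int_0^{\theta_0}\theta^2\varphi\,d\theta.
\end{equation}
In particular $\|v\|\le C$. If moreover $\|y\|_\infty\le a$, then $\varphi\ge0$ on $[0,1/a]$, while $\varphi\ge\frac12$ on $[0,\frac13]$. So we can fix a small absolute constant $a$ such that $v_\mu(y)/y_\mu^3\ge c$ for all such $y$.

\smallskip\noindent\textbf{Step 2: the largest coordinate wins.}
With probability tending to one, $Z$ has the following standard properties:
\begin{itemize}
\item $\|Z\|^2\le2M$, and at least $M/3$ coordinates satisfy $\frac15\le|Z_\mu|\le1$;
\item $\ln M\le Z_1^2\le3\ln M$, and $Z_1^2-Z_\mu^2\ge1/\ln M$ for $\mu\ge2$;
\item at most $M^{4/5}$ coordinates satisfy $Z_\mu^2>\frac12\ln M$.
\end{itemize}
We work on this event. Solve $\bar y'=v(\bar y)$ with $\bar y(0)=Z/\sqrt M$, up to the first time $T$ at which $\|\bar y\|_\infty=a$ or $\bar y$ reaches $\partial\Omega$. By Step 1,
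\[
(\bar y_\mu^{-2})'=-2k(\bar y)+O(\bar y_\mu^2)\le-c.
\]
So every $|\bar y_\mu|$ increases, $T\le CM/\ln M$, and $\bar y_\mu^{-2}(t)\ge a^{-2}+c(T-t)$. The last bound gives $\int_0^T\bar y_\mu^2\,dt\le C\ln M$. Subtracting the equations for $\mu$ and for $1$, we obtain
\[
\bar y_\mu^{-2}(t)\ge M/Z_\mu^2-M/Z_1^2-C\ln M.
\]
Hence $\bar y_\mu^2\le C(\ln M)^3/M$ for all $\mu\ge2$, and $\bar y_\mu^2\le3Z_\mu^2/M$ if $Z_\mu^2\le\frac12\ln M$. It follows that $\|\bar y\|^2\le7$, and that at least $M/3$ coordinates keep $\sqrt M|\bar y_\mu|\in[\frac15,2]$. The ball of radius $\frac1{50}$ around $\bar y(t)$ thus lies in $\Omega$. Consequently $\bar y_1(T)=a$.

\smallskip\noindent\textbf{Step 3: the solution avoids lattices.}
We claim that there is an absolute constant $c_1\in(0,\frac1{50})$ such that, with probability tending to one,
\begin{equation}\label{lattice}
\dist(\theta\bar y(t),\pi\Z^M)\ge2c_1\sqrt M\qquad\text{for all }t\le T,\ \theta\in[\theta_0,e^M].
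\end{equation}
Fix $t\le M$ and $\theta\ge\theta_0$. By Liouville's formula and the bound on $\operatorname{div}v$, the law of $\bar y(t)$, restricted to the event of Step 2 and to $\{t\le T\}$, has density at most $M^{M/2}e^{CM}$.

Tile $\R^M$ by cubes of side $\pi/\theta$ centred on $(\pi/\theta)\Z^M$. Those that meet $\Omega$ lie in the ball of radius $13$, whose volume is at most $(C/\sqrt M)^M$. In each cube, the points with $\dist(\theta y,\pi\Z^M)\le3c_1\sqrt M$ occupy a fraction at most $(Cc_1)^M$. So the probability that $\bar y(t)$ is such a point is at most $(Cc_1)^M\le e^{-3M}$, for small $c_1$. Take a union bound over a grid of mesh $1$ in $\theta$ and $e^{-M}$ in $t$. Between neighbouring grid points $\theta\bar y(t)$ moves by $O(1)$, and \eqref{lattice} follows.

\smallskip\noindent\textbf{Step 4: trajectories follow the smooth solution.}
Let $t\le T$, and let $y$ satisfy $D:=\|y-\bar y(t)\|+e^{-c_1^2M/4}\le c_1$. We show that
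\begin{equation}\label{approx}
\|g-v(y)-\lambda(y)y\|\le CD\qquad\text{for all }g\in\DD(y).
\end{equation}
Put $\Theta=c_1\sqrt M/D\in[2\theta_0,e^M]$. By \eqref{lattice}, $\dist(\theta y,\pi\Z^M)\ge c_1\sqrt M$ for $\theta\in[\theta_0,\Theta]$. Since $|\cos x|\le\exp(-\frac12\dist(x,\pi\Z)^2)$, both $|\varphi|$ and $|\varphi_\mu|$ are at most $Ce^{-c_1^2M/2}$ on that interval.

Fix a smooth even function $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. The function $F(x)=\frac2\pi\int_0^1\chi(\theta)\sin(\theta x)\,d\theta/\theta$ is odd, and its derivative is a Schwartz function of integral $2$. So $|F(x)-\sign x|\le C/(1+x^2)$. By Esseen's concentration inequality \cite{Pet}, $(\zeta,y)$ falls in any given interval of length $1/\Theta$ with probability at most $C\Theta^{-1}\int_0^\Theta|\varphi|\,d\theta$. Therefore
\[
\bigl|g_\mu-\E[\zeta_\mu F(\Theta(\zeta,y))]\bigr|\le C\bigl(\Theta^{-1}+e^{-c_1^2M/2}\bigr).
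\]
Moreover,
\[
\E[\zeta_\mu F(\Theta(\zeta,y))]=\frac2\pi\int_0^\Theta\chi(\theta/\Theta)\sin(\theta y_\mu)\varphi_\mu\,\frac{d\theta}\theta=v_\mu(y)+\lambda(y)y_\mu+O\bigl(Me^{-c_1^2M/2}\bigr).
\]
Since $\sqrt M/\Theta=D/c_1$, these two estimates prove \eqref{approx}.

Now let $w$ be any trajectory started at $Z$. Define
\[
\rho(t)=\sqrt M\exp\int_0^t\lambda(\bar y),\qquad y(t)=\frac1{\rho(t)}\,w\Bigl(\int_0^t\rho\Bigr).
\]
Then $y(0)=\bar y(0)$ and $y'\in\DD(y)-\lambda(\bar y)y$. By \eqref{approx} and the Lipschitz bounds of Step 1, $D'\le CD$ as long as $D\le c_1$. Hence
\[
D(T)\le\exp\bigl(CM/\ln M-c_1^2M/4\bigr)\to0.
\]

\smallskip\noindent\textbf{Step 5: a macroscopic lead grows.}
Restart the trajectory at this time and rescale it, so that $w(0)=y(T)$. Write $w=(w_1,u)$. Then $w_1(0)=a+o(1)$, $\frac1{10}\le\|u(0)\|\le3$ and $\|u(0)\|_\infty=o(1)$.

For $g\in\DD(w)$ we have $\|g\|\le1$. Averaging over $\zeta_\mu$ first shows that $g_\mu w_\mu\ge0$ and
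\[
|g_\mu|\le\P\Bigl(\Bigl|\sum_{\nu\ne\mu}\zeta_\nu w_\nu\Bigr|\le|w_\mu|\Bigr).
\]
Thus $\frac1{10}\le\|u(s)\|\le3+s$, and the Berry--Esseen theorem gives $|g_\mu|\le C\|u\|_\infty$ for $\mu\ge2$. So $\|u\|_\infty=o(1)$ on every bounded time interval. On such an interval, $Y=\sum_{\mu\ge2}\zeta_\mu w_\mu/\|u\|$ is uniformly asymptotically standard Gaussian.

Put $x=w_1/\|u\|$. Averaging over $\zeta_1$ first gives $\dot w_1\ge\P(|Y|<x)$ and $\frac d{ds}\|u\|\le\E[|Y|\mathbf 1_{|Y|\ge x}]$. Hence
\begin{equation}\label{last}
\|u\|\,\dot x\ge\P(|Y|<x)-x\,\E\bigl[|Y|\mathbf 1_{|Y|\ge x}\bigr].
\end{equation}
On bounded time intervals, the right-hand side is $\Phi(x)-x\Phi'(x)+o(1)$. The function $\Phi(x)-x\Phi'(x)$ is positive and increasing for $x>0$, and $x(0)\ge a/4$. So $\dot x\ge c/(3+s)$, and $x$ reaches $10$ at a time bounded independently of $M$.

For $x\ge10$, the bounds $\E Y^2=1$ and $\E Y^4\le3$ show that the right-hand side of \eqref{last} is at least $1-4/x^2$, whatever $u$ is. Therefore $x\to\infty$. Since $\Gamma(w)\ge\|u\|(x-\sqrt M)$, the proposition is proved. \qed

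\end{document}
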